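# A short proof that perturbed Allen–Cahn equations converge to forced mean curvature flow, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mugnai and Röger proved that, in dimensions 2 and 3, solutions of the Allen–Cahn equation with square-integrable forcing converge to an integral $L^2$-flow moving by forced mean curvature. Their proof rests on the compactness theorem of Röger and Schätzle. We give a short proof that assumes neither this theorem nor any other result on phase-field limits. An energy estimate for $|\nabla u|-\sqrt{2W(u)}$ controls the discrepancy, and an explicit one-dimensional identity gives integrality. The proof works in every dimension $n\ge2$.

## 1. Introduction

Let $W(r)=\frac14(1-r^2)^2$ and $c_0=\int_{-1}^1\sqrt{2W}$. To a function $u$ and a number $\varepsilon>0$ we associate the energy density, discrepancy, chemical potential and stress tensor:
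$$
e=\frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon,\qquad
\xi=\frac\varepsilon2|\nabla u|^2-\frac{W(u)}\varepsilon,
$$
$$
w=-\varepsilon\Delta u+\frac{W'(u)}\varepsilon,\qquad
S=eI-\varepsilon\nabla u\otimes\nabla u .
$$
Direct computation gives
$$
\operatorname{div}S=w\nabla u,\qquad \operatorname{tr}S=(n-1)e-\xi,\qquad S\le eI. \tag{1}
$$

For $u=u_\varepsilon$ we write $e_\varepsilon,\xi_\varepsilon$, and so on. Throughout, $\varepsilon\to0$ along a sequence, and $\rightharpoonup$ denotes convergence of Radon measures.

A Radon measure is *rectifiable* if it equals $\theta\mathcal H^{n-1}\llcorner\Sigma$ with $\Sigma$ countably $(n-1)$-rectifiable. It is an *integral varifold* if moreover $\theta$ is integer-valued. We write $\nu$ for a unit normal to its approximate tangent plane. The sign of $\nu$ never matters.

### The theorem

Let $\Omega\subset\mathbb R^n$ be a bounded open set with Lipschitz boundary, and let $\Omega_T=(0,T)\times\Omega$. Consider
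$$
\varepsilon\partial_tu_\varepsilon=\varepsilon\Delta u_\varepsilon-\frac1\varepsilon W'(u_\varepsilon)+g_\varepsilon\quad\text{in }\Omega_T \tag{2}
$$
with homogeneous Neumann conditions. Solutions are understood in the usual class for finite-energy data and $L^2$ forcing: $u_\varepsilon\in C([0,T];H^1\cap L^4)$, the functions $\partial_tu_\varepsilon$, $\Delta u_\varepsilon$, $u_\varepsilon^3$ lie in $L^2(\Omega_T)$, and the boundary condition holds weakly. Put $\mu^t_\varepsilon=e_\varepsilon(t,\cdot)\,dx$.

**Theorem 1.** *Let $n\ge2$, let $u_\varepsilon$ solve (2), and assume*
$$
\sup_\varepsilon\Big(\mu_\varepsilon^0(\Omega)+\int_{\Omega_T}\frac{g_\varepsilon^2}{\varepsilon}\Big)<\infty .
$$
*Then there are a subsequence, a function $u$, Radon measures $\mu^t$ and $\mu=dt\otimes\mu^t$, and fields $v,H,g\in L^2(\mu;\mathbb R^n)$ with the following properties.*

1. *$u_\varepsilon\to u$ in $C([0,T];L^1(\Omega))$, and*
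$$u\in BV(\Omega_T)\cap L^\infty(0,T;BV(\Omega;\{\pm1\}))\cap C^{0,1/2}([0,T];L^1(\Omega)).$$
2. *For every $t\in[0,T]$, $\mu_\varepsilon^t\rightharpoonup\mu^t$ and $\mu^t\ge\frac{c_0}2|\nabla u(t,\cdot)|$. Also $e_\varepsilon\,dx\,dt\rightharpoonup\mu$.*
3. *$(c_0^{-1}\mu^t)$ is an $L^2$-flow with generalized velocity $v$. That is, for a.e. $t$ the measure $c_0^{-1}\mu^t$ is an integral varifold with weak mean curvature $H(t,\cdot)$, we have $v\perp T_x\mu^t$ $\mu$-a.e., and*
$$
\Big|\int(\partial_t\zeta+\nabla\zeta\cdot v)\,d\mu\Big|\le C\|\zeta\|_\infty\qquad\text{for all }\zeta\in C^1_c(\Omega_T). \tag{3}
$$
4. *$-g_\varepsilon\nabla u_\varepsilon\,dx\,dt\rightharpoonup g\mu$, and $v=H+g$ holds $\mu$-a.e.*

For $n=2,3$ this is the main theorem of Mugnai and Röger [MR11, Theorem 3.1]. Time-independent functions with Neumann boundary values solve (2) with $g_\varepsilon=w_\varepsilon$, so any proof must deal with a static problem. We prove the following statement in full.

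**Theorem 2.** *Let $n\ge2$, let $U\subset\mathbb R^n$ be open, and let $u_\varepsilon\in H^2_{\rm loc}(U)\cap L^6_{\rm loc}(U)$ satisfy*
$$
\sup_\varepsilon\int_U\Big(e_\varepsilon+\frac{w_\varepsilon^2}\varepsilon\Big)<\infty,\qquad \mu_\varepsilon:=e_\varepsilon\,dx\rightharpoonup\mu .
$$
*Then $\xi_\varepsilon\to0$ in $L^1_{\rm loc}(U)$, the measure $c_0^{-1}\mu$ is an integral varifold, and*
$$
\varepsilon\nabla u_\varepsilon\otimes\nabla u_\varepsilon\,dx\rightharpoonup\nu\otimes\nu\,\mu. \tag{4}
$$

### Previous work

For $n=2,3$, Theorem 2 is the core of the forty-page paper of Röger and Schätzle [RS]. Their bound on $\xi^+$ refines a maximum principle argument of Chen [C], using an auxiliary Dirichlet problem and elliptic regularity. Their integrality proof follows Hutchinson and Tonegawa [HT] and separates the transition layers with a further monotonicity formula. The proof in [MR11] combines [RS], the analysis of the action functional in [MR08], and the theory of measure-function pairs.

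To my knowledge this is still the only proof of the theorem of [MR11], and recent applications such as [JM] quote it for $n=2,3$. The related results that I know in higher dimensions need other hypotheses:

- The parabolic results [I, T, TT] treat zero forcing or forcing of transport type.
- Nguyen and Wang [NW] assume a uniform $L^\infty$ bound, and an $L^q$ bound with $q>n-1$ on the diffuse mean curvature.
- De Rosa and Pigati [DP] give a different route to rectifiability and integrality, which also covers anisotropic energies, for critical points of bounded Morse index.

### What is new

The restriction $n\le3$ is removed from both theorems, and the long parts of the known proof are replaced as follows.

- **Positive discrepancy.** Testing one identity gives $\int\xi^+\le C\varepsilon$ (Lemma 3(a)). No maximum principle, pointwise bound or iteration is needed.
- **Rectifiability.** With this rate, $\xi^+/\varepsilon$ acts as a bounded first variation at all scales above $\varepsilon$. A single differential inequality then gives both $\xi_\varepsilon\to0$ and positive density (Section 3).
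- **Integrality.** An explicit identity bounds the distance of the energy on a line from $c_0\mathbb Z$ (Lemma 4). Layers are never located, separated or compared with the optimal profile.

In the time-dependent problem, the fields $v,H,g$ and their normality then follow from (4) and the Riesz representation theorem.

Several ideas are borrowed. Lemma 3(a) is an integral form of Modica's inequality [M]. Working with a difference of square roots parallels the Jaffe–Taubes estimate for vortices [JT]. The monotonicity computation is standard [HT]. Proving positive density only almost everywhere, and then slicing along normal lines, is also the strategy of [DP]. Step 2 of Section 4 is Allard's strong constancy argument [A86], which we reproduce. Steps 1–3 of Section 5 follow the standard lines of [MM, MR08].

### Tools

Besides basic facts on Sobolev and $BV$ functions and on rectifiable measures, we use three textbook theorems.

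**(B) Besicovitch's covering theorem** [S], in this form. Let $\alpha,\alpha'$ be finite absolutely continuous measures on $B_2$. Suppose each point of a Borel set $Z\subset B_1$ is the centre of a ball $B$ of radius at most 1 with $\alpha(B)\le\alpha'(B)$. Then $\alpha(Z)\le C(n)\,\alpha'(B_2)$.

**(R) Allard's rectifiability theorem** [A72, 5.5], [S, §42]. Let $V$ be an $(n-1)$-varifold with locally bounded first variation and weight $\mu$. Suppose $\liminf_{r\to0}r^{1-n}\mu(B_r(x))>0$ for $\mu$-a.e. $x$. Then $\mu$ is rectifiable and $V=\mu\otimes\delta_{T_x\mu}$.

**(CZ) The Calderón–Zygmund weak $L^1$ estimate** [St, Ch. II–III]. Let $\Gamma$ be the fundamental solution of $\Delta$ on $\mathbb R^k$. For $f\in C_c^\infty(\mathbb R^k)$ and $\sigma>0$,
$$|\{|\Gamma*\partial_i\partial_jf|>\sigma\}|\le C(k)\,\|f\|_{L^1}/\sigma .$$
For $k=1$ this is Chebyshev's inequality.

## 2. Three energy estimates

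We use the scaling
$$
\tilde u(x)=u(x_0+rx),\qquad\tilde\varepsilon=\varepsilon/r. \tag{5}
$$
On corresponding sets, it multiplies the integrals of $e$, $\xi$ and $S$ by $r^{1-n}$, and that of $w^2/\varepsilon$ by $r^{3-n}$.

**Lemma 3.** *Let $u$ be smooth on $B_3$, let $0<\varepsilon\le1$, and suppose $\int_{B_3}(e+w^2/\varepsilon)\le A$. Then, with $C=C(n)$:*

(a) $\displaystyle\int_{B_2}\xi^+\le CA\varepsilon$.

(b) $\displaystyle\int_{B_2\cap\{|u|\ge1-\tau\}}e\le CA(\tau+\varepsilon)$ *for $0<\tau\le\frac12$.*

(c) $\displaystyle\int_{B_2}\varepsilon^3|\nabla\partial_iu|^2\le C\int_{B_3}\varepsilon(\partial_iu)^2+CA\varepsilon^2$ *for each $i$.*

*Proof of (a).* First let $\varepsilon=1$. We show that on any open set, and for any test function $\eta\ge0$,
$$
\int\eta^2\Big[\big(|\nabla u|-\sqrt{2W(u)}\big)^+\Big]^2\le C\int\big(\eta^2w^2+|\nabla\eta|^2|\nabla u|^2\big). \tag{6}
$$

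Let $s(r)=(1-r^2)/\sqrt2$, so that $W=s^2/2$, $s'=-\sqrt2\,r$ and $s''=-\sqrt2$. Put
$$a=|\nabla u|,\qquad p=a-s(u),\qquad N=\nabla u/a\quad\text{on }\{a>0\}.$$
Since $\Delta u=ss'-w$, on $\{a>0\}$ we have
$$
\begin{aligned}
\Delta a&=a|\nabla N|^2+N\cdot\nabla\Delta u=a|\nabla N|^2+(s'^2+ss'')a-N\cdot\nabla w,\\
\Delta s(u)&=s'^2s-s'w+s''a^2 .
\end{aligned}
$$
Subtracting gives the key identity
$$
-\Delta p+(2u^2+\sqrt2\,a)\,p+a|\nabla N|^2=N\cdot\nabla w+\sqrt2\,uw. \tag{7}
$$

For $\delta>0$ let $\psi=(a-s(u)^+-\delta)^+$. This function is locally Lipschitz, is supported in $\{a\ge\delta\}$, and satisfies $\psi\le a$. Testing (7) with $\eta^2\psi$ gives
$$
\int\eta^2L=-2\int\eta\psi\,\nabla\eta\cdot\nabla p+\int w\big(\sqrt2\,u\eta^2\psi-\operatorname{div}(\eta^2\psi N)\big), \tag{8}
$$
where all integrals are over $\{\psi>0\}$ and
$$
L=\nabla p\cdot\nabla\psi+(2u^2+\sqrt2\,a)p\psi+a\psi|\nabla N|^2 .
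$$
We compare $L$ with
$$Q^2:=|\nabla\psi|^2+\psi^2(1+u^2+|\nabla N|^2).$$
Up to a null set, $\{\psi>0\}$ splits into two parts.

- Where $|u|<1$, we have $p=\psi+\delta$ and $\sqrt2\,a\ge1-u^2$. Hence $L\ge Q^2$.
- Where $|u|>1$, we have $p\ge a=\psi+\delta$ and $\nabla p=\nabla\psi+\sqrt2\,u\nabla u$. Hence $\nabla p\cdot\nabla\psi\ge\frac12|\nabla\psi|^2-u^2a^2$. Also $2u^2p\psi-u^2a^2\ge u^2(\psi^2-\delta^2)$. Therefore $L\ge\frac12Q^2-\delta^2u^2$.

On both parts, $\psi|\nabla p|\le CaQ$ and $|u|\psi+|\operatorname{div}(\psi N)|\le CQ$. So (8) yields
$$
\frac12\int\eta^2Q^2\le C\int\eta Q\,\big(\eta|w|+a|\nabla\eta|\big)+2\int\eta|w|\,a|\nabla\eta|+\delta^2\int\eta^2u^2 .
$$
Absorb $\eta Q$ by Young's inequality, use $Q\ge\psi$, and let $\delta\to0$. Since $s^+\le\sqrt{2W}$, this proves (6).

For the rest of the proof fix $\eta\in C_c^\infty(B_3;[0,1])$ with $\eta=1$ on $B_2$. For general $\varepsilon$ put $q=(\varepsilon|\nabla u|-\sqrt{2W(u)})^+$. Rescaling (6) gives
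$$
\int_{B_2}q^2\le C\int_{B_3}\big(\varepsilon^2w^2+\varepsilon^4|\nabla u|^2\big)\le CA\varepsilon^3 .
$$
Since $\xi^+\le q|\nabla u|$ and $\int_{B_3}|\nabla u|^2\le2A/\varepsilon$, the Cauchy–Schwarz inequality gives (a).

*Proof of (b).* Let $\gamma(r)=r-\operatorname{sgn}r$ for $|r|\ge1-\tau$, and let $\gamma(r)=-\tau r/(1-\tau)$ otherwise. In the first range, $\gamma'=1$ and $\gamma W'\ge W$. In the second, $\gamma'\ge-2\tau$ and $\gamma W'\ge0$. Everywhere $\gamma^2\le4W$.

Test the definition of $w$ with $\eta\gamma(u)$ and use Cauchy–Schwarz:
$$
\int\eta\Big(\varepsilon\gamma'(u)|\nabla u|^2+\frac{\gamma(u)W'(u)}\varepsilon\Big)=\int\gamma(u)\,(\eta w-\varepsilon\nabla\eta\cdot\nabla u)\le CA\varepsilon .
$$
The left side is at least $\int_{B_2\cap\{|u|\ge1-\tau\}}e-4\tau A$.

*Proof of (c).* The function $f=\partial_iu$ solves $-\varepsilon\Delta f+\varepsilon^{-1}W''(u)f=\partial_iw$. Test with $\varepsilon^2\eta^2f$ and use $W''\ge-1$:
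$$
\int\varepsilon^3\eta^2|\nabla f|^2\le\int\Big(\varepsilon\eta^2f^2-2\varepsilon^3\eta f\,\nabla\eta\cdot\nabla f-\varepsilon^2w\,\partial_i(\eta^2f)\Big).
$$
By Young's inequality, the right side is at most half the left side plus $C\int_{B_3}\varepsilon(f^2+w^2)$. Finally, $\int_{B_3}\varepsilon w^2\le A\varepsilon^2$. ∎

## 3. Proof of Theorem 2: discrepancy and rectifiability

Theorem 2 is local. By (5) we may assume $\overline{B_3}\subset U$ and prove the conclusions in $B_1$. We may also assume that $\varepsilon<1$ and that $u_\varepsilon$ is smooth. Indeed, mollifying at a small enough scale changes $\varepsilon\nabla u_\varepsilon\otimes\nabla u_\varepsilon$, $W(u_\varepsilon)/\varepsilon$ and $w_\varepsilon^2/\varepsilon$ by $o(1)$ in $L^1(B_3)$. From now on constants may depend on the assumed bound.

Define
$$
\beta_\varepsilon=\Big(|w_\varepsilon||\nabla u_\varepsilon|+\frac{\xi_\varepsilon^+}\varepsilon\Big)dx,\qquad\lambda_\varepsilon=\xi_\varepsilon^-\,dx\le\mu_\varepsilon .
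$$
By Cauchy–Schwarz and Lemma 3(a), $\beta_\varepsilon(B_2)\le C$.

Given $M\ge1$, let $G_\varepsilon$ be the relatively closed set of *good* points $x\in B_1$, those for which
$$
\mu_\varepsilon(B_\varepsilon(x))\ge\frac{\varepsilon^{n-1}}M
\qquad\text{and}\qquad
\beta_\varepsilon(B_r(x))\le M\mu_\varepsilon(B_r(x))\ \text{ for all }r\in[\varepsilon,1]. \tag{9}
$$

**Step 1: most points are good.** We claim that
$$
\omega(M):=\limsup_{\varepsilon\to0}\mu_\varepsilon(B_1\setminus G_\varepsilon)\longrightarrow0\qquad\text{as }M\to\infty. \tag{10}
$$
By (B), the second condition in (9) fails on a set of $\mu_\varepsilon$-measure at most $C/M$.

Let $Z\subset B_1$ be the set where the first condition fails. The function $f=\min\{W(u_\varepsilon),1\}$ satisfies $|\nabla f|+f/\varepsilon\le Ce_\varepsilon$. For $x\in Z$, the Sobolev inequality on $B=B_\varepsilon(x)$ therefore gives
$$
\int_Bf^{\frac n{n-1}}\le C\mu_\varepsilon(B)^{\frac n{n-1}}\le C\varepsilon M^{-\frac1{n-1}}\mu_\varepsilon(B).
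$$
By (B), $\varepsilon^{-1}\int_Zf^{n/(n-1)}\le CM^{-1/(n-1)}$.

Where $|u_\varepsilon|<1-\tau$ we have
$$e_\varepsilon=\xi_\varepsilon+2W(u_\varepsilon)/\varepsilon\le\xi_\varepsilon^++C_\tau\,\varepsilon^{-1}f^{n/(n-1)}.$$
Together with Lemma 3(a) and (b), this gives
$$
\omega(M)\le C/M+C_\tau M^{-1/(n-1)}+C\tau .
$$
Letting $M\to\infty$ and then $\tau\to0$ proves (10).

**Step 2: monotonicity at good points.** Let $x\in G_\varepsilon$ and $m(r)=\mu_\varepsilon(B_r(x))$. Apply the divergence theorem on $B_r(x)$ to the field $y\mapsto S_\varepsilon(y)(y-x)$. By (1), for $\varepsilon\le r\le1$,
$$
\begin{aligned}
r\,m'(r)&\ge(n-1)m(r)-\int_{B_r(x)}\big(\xi_\varepsilon+r|w_\varepsilon||\nabla u_\varepsilon|\big)\\
&\ge(n-1)m(r)+\lambda_\varepsilon(B_r(x))-r\beta_\varepsilon(B_r(x)).
\end{aligned}
$$
Divide by $r\,m(r)$, integrate from $\varepsilon$, and use (9):
$$
\log\frac{m(r)}{r^{n-1}}\ \ge\ -\log M-M+\int_\varepsilon^r\frac{\lambda_\varepsilon(B_\rho(x))}{\mu_\varepsilon(B_\rho(x))}\,\frac{d\rho}\rho . \tag{11}
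$$

**Step 3: the discrepancy vanishes.** Take $r=1$ in (11). Since $m(1)\le C$, each $x\in G_\varepsilon$ has a radius $\rho\in[\varepsilon,1]$ with
$$\lambda_\varepsilon(B_\rho(x))\le \frac{C_M}{|\log\varepsilon|}\,\mu_\varepsilon(B_\rho(x)).$$
By (B), $\lambda_\varepsilon(G_\varepsilon)\to0$. Hence $\limsup_\varepsilon\lambda_\varepsilon(B_1)\le\omega(M)$ for every $M$. By (10) and Lemma 3(a), $\xi_\varepsilon\to0$ in $L^1(B_1)$.

**Step 4: the density is positive.** Let $G=\bigcap_{\delta>0}\overline{\bigcup_{\varepsilon<\delta}G_\varepsilon}$. Each $x\in G$ is a limit of points $x_\varepsilon\in G_\varepsilon$ along a subsequence. So (11) gives
$$\mu(\overline{B_r(x)})\ge M^{-1}\exp(-M)\,r^{n-1}\qquad\text{for }0<r\le1 .$$
The open sets $B_1\setminus\overline{\bigcup_{\varepsilon<\delta}G_\varepsilon}$ have $\mu$-measure at most $\omega(M)$, and they increase to $B_1\setminus G$ as $\delta\downarrow0$. Thus $\mu(B_1\setminus G)\le\omega(M)$. By (10), $\mu$ has positive lower density $\mu$-a.e. in $B_1$.

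**Step 5: rectifiability.** Let $N_\varepsilon=\nabla u_\varepsilon/|\nabla u_\varepsilon|$, taken to be a fixed unit vector where $\nabla u_\varepsilon=0$. Then
$$
\varepsilon\nabla u_\varepsilon\otimes\nabla u_\varepsilon=(e_\varepsilon+\xi_\varepsilon)\,N_\varepsilon\otimes N_\varepsilon. \tag{12}
$$
Let $V$ be any subsequential limit in $B_1$ of the varifolds $\mu_\varepsilon\otimes\delta_{N_\varepsilon^\perp}$. Its weight is $\mu$. By (12), Step 3 and (1), for $X\in C^1_c(B_1;\mathbb R^n)$,
$$
\delta V(X)=\lim\int S_\varepsilon:\nabla X=-\lim\int w_\varepsilon\nabla u_\varepsilon\cdot X\le C\|X\|_\infty .
$$
By Step 4 and (R), $\mu$ is rectifiable and $V=\mu\otimes\delta_{T_x\mu}$. In particular $V$ does not depend on the subsequence. Now (4) follows from (12) and Step 3.

## 4. Proof of Theorem 2: integrality

Put $\kappa=\pi/c_0$. We must show that the density $\theta$ of $\mu$ satisfies $\sin(\kappa\theta)=0$. We begin with an inequality for arbitrary functions of one variable.

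**Lemma 4.** *Let $u\in C^2([-1,1])$ and $0<\varepsilon\le1$, and let $e,\xi,w$ be the associated one-dimensional quantities. Let $\chi:[-1,1]\to[0,1]$ be continuous and equal to 1 on $[-\frac12,\frac12]$. Then, with an absolute constant $C$,*
$$
\Big|\sin\Big(\kappa\int_{-1}^1\chi e\Big)\Big|\le CR,\qquad
R:=\int_{-1}^1\big(|\xi|+\sqrt{W(u)}\,|w|\big)+\int_{\frac12\le|z|\le1}e .
$$

*Proof.* With $s(r)=(1-r^2)/\sqrt2$ as before, define
$$
\varphi(r)=\kappa\int_{-1}^rs,\qquad b(r)=\frac{\sin\varphi(r)}{s(r)} .
$$
We have $\varphi(-1)=0$, $\varphi(1)=\pi$ and $\varphi'(\pm1)=0$. So $\sin\varphi$ vanishes to second order at the simple zeros $\pm1$ of $s$. Hence $b$ is smooth, and on all of $\mathbb R$ we have $|\sin\varphi|\le Cs^2$ and $|b|\le C|s|$.

Differentiating $sb=\sin\varphi$ and multiplying by $s$ gives
$$
\kappa s^2\cos\varphi=W'b+s^2b'. \tag{13}
$$
In particular $b'=\kappa\cos\varphi-s's^{-2}\sin\varphi$ is bounded on $\mathbb R$.

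Choose $z_-\in[-1,-\frac12]$ and $z_+\in[\frac12,1]$ with $e(z_\pm)\le2R$. Set
$$
\Theta(z)=\frac\kappa\varepsilon\int_{z_-}^zs(u)^2,\qquad
J=\sin\Theta\,\cos\varphi(u)-\varepsilon u'\,b(u)\cos\Theta .
$$
(On an exact transition layer, $\varepsilon u'=\pm s(u)$ and $J=\sin(\Theta\mp\varphi(u))$ is constant.) When we differentiate $J$, the two terms containing $\sin\Theta$ cancel, because $sb=\sin\varphi$. By (13),
$$
J'=\cos\Theta\,\Big(\frac{\kappa s^2\cos\varphi}\varepsilon-\varepsilon u''b-\varepsilon u'^2b'\Big)=\cos\Theta\,\big(w\,b(u)-2\xi\,b'(u)\big).
$$
Thus $|J(z_+)-J(z_-)|\le CR$.

At both points $z_\pm$ we have $|\varepsilon u'b(u)|+|\sin\varphi(u)|\le C\varepsilon e\le CR$. Since $\Theta(z_-)=0$, it follows that at $z_+$
$$
|\sin\Theta|\le|\sin\Theta\cos\varphi(u)|+|\sin\varphi(u)|\le CR .
$$
Finally $s(u)^2/\varepsilon=e-\xi$, so $|\Theta(z_+)-\kappa\int\chi e|\le\kappa R$. ∎

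**Step 1: blow-up.** Pass to a subsequence with $\varepsilon^{-1}w_\varepsilon^2\,dx\rightharpoonup\alpha$. By rectifiability and differentiation of measures, $\mu$-a.e. $x_0\in B_1$ has these properties:

- $\mu$ has an approximate tangent plane at $x_0$, with multiplicity $\theta\in(0,\infty)$;
- $x_0$ is a $\mu$-Lebesgue point of $\nu\otimes\nu$;
- $\alpha(B_r(x_0))=O(r^{n-1})$ as $r\to0$.

Fix such a point. Choose coordinates $x=(y,z)\in\mathbb R^{n-1}\times\mathbb R$ in which the tangent plane is $\{z=0\}$. Apply (5), and let first $\varepsilon\to0$ and then $r\to0$. By Section 3, a diagonal choice gives a new sequence of smooth functions, again written $u_\varepsilon$ with $\varepsilon\to0$, that has bounded energy on $B_3$ and satisfies
$$
\mu_\varepsilon\rightharpoonup\theta\,\mathcal H^{n-1}\llcorner\{z=0\},\qquad
\int_{B_3}\Big(|\xi_\varepsilon|+\varepsilon|\nabla_yu_\varepsilon|^2+\frac{w_\varepsilon^2}\varepsilon\Big)\to0. \tag{14}
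$$
Here the $\nabla_y$ term tends to zero by (4) and the Lebesgue point property. The last term tends to zero because $r^{3-n}\alpha(\overline{B_{3r}(x_0)})=O(r^2)$. By Lemma 3(c), also
$$
\int_{B_2}\varepsilon^3|\Delta_yu_\varepsilon|^2\to0. \tag{15}
$$

Let $D'\subset D$ be the balls of radii $\frac12$ and $1$ about the origin in $\mathbb R^{n-1}$. Fix $\eta\in C_c^\infty(D\times(-1,1);[0,1])$ with $\eta=1$ on $D'\times[-\frac12,\frac12]$. The energy on the line through $y$ is
$$
E_\varepsilon(y)=\int\eta\,e_\varepsilon\,dz .
$$
By (14), $E_\varepsilon\to\theta\,\eta(\cdot,0)$ in distributions.

**Step 2: $E_\varepsilon\to\theta$ in measure on $D'$.** Integrate the first $n-1$ components of
$$\operatorname{div}(\eta S_\varepsilon)=S_\varepsilon\nabla\eta+\eta w_\varepsilon\nabla u_\varepsilon$$
with respect to $z$. This gives
$$
\nabla E_\varepsilon=\operatorname{div}F_\varepsilon+h_\varepsilon,\qquad F_\varepsilon=\int\eta\,\varepsilon\nabla_yu_\varepsilon\otimes\nabla_yu_\varepsilon\,dz .
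$$
All these functions are smooth and compactly supported in $D$. Moreover $h_\varepsilon$ is bounded in $L^1$, and $F_\varepsilon\to0$ in $L^1$ by (14). With $\Gamma$ the fundamental solution on $\mathbb R^{n-1}$,
$$
E_\varepsilon=\Gamma*\Delta E_\varepsilon=\sum_{i,j}\Gamma*\partial_i\partial_jF_\varepsilon^{ij}+\sum_i\partial_i\Gamma*h_\varepsilon^i .
$$
The first sum tends to zero in distributions, and also in measure by (CZ). The second sum is precompact in $L^1(D)$ by the Kolmogorov–Riesz criterion, since $\nabla\Gamma\in L^1_{\rm loc}$. It therefore converges in $L^1(D)$ to its distributional limit $\theta\,\eta(\cdot,0)$. This proves the claim.

**Step 3: conclusion.** For $y\in D'$, apply Lemma 4 to $u_\varepsilon(y,\cdot)$ with $\chi=\eta(y,\cdot)$. The one-dimensional energy density and discrepancy are $e_\varepsilon-\frac\varepsilon2|\nabla_yu_\varepsilon|^2$ and $\xi_\varepsilon-\frac\varepsilon2|\nabla_yu_\varepsilon|^2$. The one-dimensional chemical potential is $w_\varepsilon+\varepsilon\Delta_yu_\varepsilon$. Integrating in $y$ gives
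$$
\begin{aligned}
\int_{D'}|\sin(\kappa E_\varepsilon)|\,dy\le{}& C\int_{B_2}\Big(|\xi_\varepsilon|+\varepsilon|\nabla_yu_\varepsilon|^2+\sqrt{W(u_\varepsilon)}\,|w_\varepsilon+\varepsilon\Delta_yu_\varepsilon|\Big)\\
&+C\mu_\varepsilon\big(\overline D\times\{\tfrac12\le|z|\le1\}\big).
\end{aligned}
$$
The right side tends to zero by (14), (15), the bound $\int_{B_2}W(u_\varepsilon)\le C\varepsilon$, and Cauchy–Schwarz. By Step 2, the left side tends to $|D'|\,|\sin(\kappa\theta)|$. Hence $\theta\in c_0\mathbb N$, and Theorem 2 is proved. ∎

## 5. Proof of Theorem 1

We pass to subsequences without relabelling. For $\zeta\in C^1(\overline{\Omega_T})$, integration by parts gives
$$
\frac d{dt}\int_\Omega\zeta e_\varepsilon=\int_\Omega\big(e_\varepsilon\partial_t\zeta-\varepsilon\partial_tu_\varepsilon\nabla u_\varepsilon\cdot\nabla\zeta+\zeta w_\varepsilon\partial_tu_\varepsilon\big). \tag{16}
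$$
In our solution class this is justified by mollifying $u_\varepsilon$ in time.

Equation (2) reads $g_\varepsilon=\varepsilon\partial_tu_\varepsilon+w_\varepsilon$. Squaring it gives
$$2w_\varepsilon\partial_tu_\varepsilon=g_\varepsilon^2/\varepsilon-\varepsilon(\partial_tu_\varepsilon)^2-w_\varepsilon^2/\varepsilon.$$
So (16) with $\zeta=1$ yields
$$
\sup_{t\in[0,T]}\mu_\varepsilon^t(\Omega)+\int_{\Omega_T}\Big(\varepsilon(\partial_tu_\varepsilon)^2+\frac{w_\varepsilon^2}\varepsilon\Big)\le C. \tag{17}
$$

**Step 1: the measures.** For $\zeta\in C_c^1(\Omega)$, (16) and (17) show that the functions $t\mapsto\mu_\varepsilon^t(\zeta)$ are uniformly bounded and have uniformly bounded variation. Apply Helly's selection theorem to a countable set of such $\zeta$ that is dense in $C_0(\Omega)$. We obtain a subsequence with $\mu_\varepsilon^t\rightharpoonup\mu^t$ for every $t\in[0,T]$. By dominated convergence, $e_\varepsilon\,dx\,dt\rightharpoonup\mu:=dt\otimes\mu^t$.

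**Step 2: the phases.** Let $\Phi(r)=\int_0^r\sqrt{2W}$. Then $|\Phi|\le C(1+W)$ and $|\nabla\Phi(u_\varepsilon)|\le e_\varepsilon$. By (17) and Cauchy–Schwarz,
$$
\int_{t_1}^{t_2}\!\!\int_\Omega|\partial_t\Phi(u_\varepsilon)|\le C|t_2-t_1|^{1/2}.
$$
By the compact embedding $W^{1,1}(\Omega)\subset L^1(\Omega)$ and the Arzelà–Ascoli theorem, a subsequence of $\Phi(u_\varepsilon)$ converges in $C([0,T];L^1(\Omega))$.

Since $\Phi'(r)\ge\operatorname{dist}(r,\{\pm1\})/\sqrt2$, we have $|r-r'|^2\le C|\Phi(r)-\Phi(r')|$. Hence $u_\varepsilon$ converges in $C([0,T];L^2(\Omega))$ to some $u$. For every $t$ we have $\int_\Omega W(u_\varepsilon(t,\cdot))\le C\varepsilon$, so $u(t,\cdot)=\pm1$ a.e. and $\Phi(u)=\frac{c_0}2u$.

The bounds on $\nabla\Phi(u_\varepsilon)$ and $\partial_t\Phi(u_\varepsilon)$ pass to the limit by lower semicontinuity. They give the stated regularity of $u$, and $\frac{c_0}2|\nabla u(t,\cdot)|\le\mu^t$ for every $t$. This proves assertions 1 and 2.

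**Step 3: time slices.** Let $A_\varepsilon(t)=\int_\Omega w_\varepsilon^2(t,\cdot)/\varepsilon$. For a.e. $t$, all $u_\varepsilon(t,\cdot)$ lie in $H^2_{\rm loc}\cap L^6$, and $\liminf_\varepsilon A_\varepsilon(t)<\infty$ by Fatou's lemma. For such $t$, Theorem 2 applies along every subsequence on which $A_\varepsilon(t)$ is bounded. In particular $c_0^{-1}\mu^t$ is an integral varifold.

Let $\nu(t,\cdot)$ be its normal. The matrix $\nu\otimes\nu$ is $\mu$-measurable in $(t,x)$. Indeed, wherever the tangent plane exists,
$$I-\nu\otimes\nu=(n-1)\lim_{r\to0}\frac{K_r}{\operatorname{tr}K_r},\qquad K_r(t,x)=\int(r-|y-x|)^+\,(y-x)\otimes(y-x)\,d\mu^t(y),$$
and $K_r$ is Borel.

For $\Xi\in C_c(\Omega_T;\mathbb R^{n\times n})$ put
$$
d_\varepsilon(t)=\Big|\int_\Omega\Xi:\varepsilon\nabla u_\varepsilon\otimes\nabla u_\varepsilon\,dx-\int_\Omega\Xi:\nu\otimes\nu\,d\mu^t\Big|\le C\|\Xi\|_\infty .
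$$
For fixed $M$, (4) gives $d_\varepsilon\mathbf 1_{\{A_\varepsilon\le M\}}\to0$ for a.e. $t$. By (17), $|\{A_\varepsilon>M\}|\le C/M$. Dominated convergence gives $\limsup_\varepsilon\int_0^Td_\varepsilon\le C\|\Xi\|_\infty/M$. Since $M$ is arbitrary,
$$
\varepsilon\nabla u_\varepsilon\otimes\nabla u_\varepsilon\,dx\,dt\rightharpoonup\nu\otimes\nu\,\mu,
\qquad S_\varepsilon\,dx\,dt\rightharpoonup(I-\nu\otimes\nu)\,\mu. \tag{18}
$$

**Step 4: the motion law.** Suppose that $\int_{\Omega_T}f_\varepsilon^2/\varepsilon\le C$. Then $f_\varepsilon\nabla u_\varepsilon$ is bounded in $L^1(\Omega_T)$, so a subsequence converges to a vector measure $\ell$. By Cauchy–Schwarz and (18), for $X\in C_c(\Omega_T;\mathbb R^n)$,
$$
|\ell(X)|^2\le C\lim_{\varepsilon\to0}\int_{\Omega_T}\varepsilon(X\cdot\nabla u_\varepsilon)^2=C\int(X\cdot\nu)^2\,d\mu .
$$
Thus $\ell$ extends to a bounded functional on $L^2(\mu;\mathbb R^n)$ that vanishes on tangential fields. By the Riesz representation theorem, it is given by a *normal* field in $L^2(\mu;\mathbb R^n)$.

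Apply this to $f_\varepsilon=-\varepsilon\partial_tu_\varepsilon$, to $f_\varepsilon=w_\varepsilon$ and to $f_\varepsilon=-g_\varepsilon$. We obtain normal fields $v,H,g\in L^2(\mu;\mathbb R^n)$ with
$$
-\varepsilon\partial_tu_\varepsilon\nabla u_\varepsilon\rightharpoonup v\mu,\qquad
w_\varepsilon\nabla u_\varepsilon\rightharpoonup H\mu,\qquad
-g_\varepsilon\nabla u_\varepsilon\rightharpoonup g\mu .
$$
Since $-\varepsilon\partial_tu_\varepsilon=w_\varepsilon-g_\varepsilon$, we have $v=H+g$. This is assertion 4.

Passing to the limit in $\operatorname{div}S_\varepsilon=w_\varepsilon\nabla u_\varepsilon$ with (18) gives
$$
\int(I-\nu\otimes\nu):\nabla X\,d\mu=-\int H\cdot X\,d\mu\qquad\text{for }X\in C_c^1(\Omega_T;\mathbb R^n).
$$
Take $X=\rho(t)Y(x)$ with $Y$ in a countable dense subset of $C_c^1(\Omega;\mathbb R^n)$. It follows that $H(t,\cdot)\in L^2(\mu^t;\mathbb R^n)$ is the weak mean curvature of $\mu^t$ for a.e. $t$.

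Finally, let $\zeta\in C^1_c(\Omega_T)$ and integrate (16) over $(0,T)$. By (17),
$$
\Big|\int_{\Omega_T}\big(e_\varepsilon\partial_t\zeta-\varepsilon\partial_tu_\varepsilon\nabla u_\varepsilon\cdot\nabla\zeta\big)\Big|=\Big|\int_{\Omega_T}\zeta\,w_\varepsilon\partial_tu_\varepsilon\Big|\le C\|\zeta\|_\infty .
$$
Letting $\varepsilon\to0$ gives (3). This proves assertion 3 and completes the proof of Theorem 1. ∎
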